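\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Po}{\mathbb{P}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Gi}{\Gamma^\infty}
\newcommand{\sat}{\vDash^{\sharp}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\LSA}{\mathsf{LSA}}
\newcommand{\ZFC}{\mathsf{ZFC}}

\title{Sealing from a Strong Cardinal Reflecting Strong Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

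\begin{document}
\maketitle

\begin{abstract}
Suppose there are proper classes of Woodin cardinals and of strong cardinals, and some strong cardinal reflects the class of strong cardinals. We show that Sealing and Partial Tower Sealing hold in every set generic extension in which a sufficiently large cardinal is countable. No supercompactness, iterability or fine structure is assumed. It follows that Sealing and the Largest Suslin Axiom are consistent relative to this hypothesis. The previous upper bound for them in the ordinary large cardinal hierarchy was a Woodin limit of Woodin cardinals.
\end{abstract}

\section{Introduction}

This paper shows that Woodin's \emph{Sealing}, and the \emph{Partial Tower Sealing} of Sargsyan and Trang \cite{PTS}, can be forced from an ordinary large cardinal hypothesis at the level of strong cardinals. The main result is Theorem \ref{thm:main}. It lowers the large cardinal upper bound for Sealing and for the Largest Suslin Axiom ($\LSA$), see Corollary \ref{cor:con}.

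All generic extensions are by set forcing. For a model $W$, let $\Gi(W)$ be the collection of universally Baire sets of reals of $W$, and abbreviate $L(\Gi(W),\R^W)$ by $L(\Gi(W))$. We use $\mathbb{Q}_{<\delta}$ for the countable stationary tower \cite{Lar}.

\begin{definition}\label{def:sealing}
\emph{Sealing} says that the following hold whenever $W$ is a generic extension of $V$ and $W'$ is a generic extension of $W$.
\begin{enumerate}
\item Every set of reals in $L(\Gi(W))$ belongs to $\Gi(W)$, and $L(\Gi(W))\vDash\AD^+$.
\item Some elementary embedding $L(\Gi(W))\to L(\Gi(W'))$ sends each $C\in\Gi(W)$ to its canonical extension.\qedhere
\end{enumerate}
\end{definition}

\begin{definition}[\cite{PTS}]\label{def:PTS}
Let $\delta$ be Woodin. \emph{Partial Tower Sealing} at $\delta$ says the following. Let $W$ be an extension of $V$ by a poset of size $<\delta$, let $G\subseteq\mathbb{Q}_{<\delta}$ be $W$-generic, and let $j_G$ be the generic embedding. Then:
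\begin{enumerate}
\item every set of reals in $L(\Gi(W))$ belongs to $\Gi(W)$;
\item the sharps of $\Gi(W)$ and $\Gi(W[G])$ exist, and there is an elementary embedding
\[l:L(\Gi(W[G]))\to L(j_G(\Gi(W)))\]
which is the identity on $\Gi(W[G])$ and maps the indiscernibles of the first model onto those of the second, preserving order.
\end{enumerate}
\end{definition}

Sealing fails in the known canonical inner models, and it marks the limit of the core model induction in its present form; see \cite{Exact}. It is therefore important to know how early in the large cardinal hierarchy it appears. Two routes to it have been known. Woodin showed that, given a proper class of Woodin cardinals, it holds after collapsing the power set of a supercompact cardinal; see \cite{Lar}, and \cite{MuSa} for a second proof. Sargsyan and Trang \cite{Iter} replaced the supercompact cardinal by a strong cardinal in a universe carrying a suitable iteration strategy for itself, and in \cite{PTS} they obtained Partial Tower Sealing in generic extensions of hod mice. They also calibrated the strength of Sealing by means of hybrid mice, and tied it to $\LSA$ \cite{Exact}. The ordinary large cardinal hypothesis from which they obtain these models, and $\LSA$ itself \cite{LSA}, is a Woodin limit of Woodin cardinals.

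We use the following much smaller cardinal, cf.\ \cite{UBH}.

\begin{definition}
A cardinal $\kappa$ \emph{reflects the class of strong cardinals} if for every $\alpha$ there is $j:V\to M$ with critical point $\kappa$ such that $j(\kappa)>\alpha$, $V_\alpha\subseteq M$, and $V$ and $M$ have the same strong cardinals below $\alpha$.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose there are proper classes of Woodin cardinals and of strong cardinals, and some strong cardinal reflects the class of strong cardinals. Then there is a cardinal $\lambda$ such that every generic extension in which $\lambda$ is countable satisfies Sealing, and Partial Tower Sealing at every Woodin cardinal.
\end{theorem}

\begin{remark}
A strong cardinal reflecting the class of strong cardinals is the cardinal that appears, inside a hod mouse, in the closing conjecture of \cite{PTS}. In Theorem \ref{thm:main} the universe is an arbitrary model of $\ZFC$. For instance, it may be a pure extender model.
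\end{remark}

Combining the theorem with the main result of \cite{Exact} gives the following.

\begin{corollary}\label{cor:con}
The hypothesis of Theorem \ref{thm:main} implies that there is a transitive model of $\ZFC+{}$``there is a proper class of Woodin cardinals''${}+{}$Sealing${}+{}$``Partial Tower Sealing holds at every Woodin cardinal''. It also implies that there is a transitive model of $\LSA$.
\end{corollary}

A Woodin cardinal $\delta$ reflects every subset of $V_\delta$, whereas here one definable class is reflected. In particular, if $\delta$ is a Woodin limit of Woodin cardinals, the hypothesis of Theorem \ref{thm:main} holds in $V_\mu$ for stationarily many $\mu<\delta$.

Our proof uses only one consequence of reflection: the strong embeddings of $\kappa$ can be chosen to preserve universal Baireness. We call such a cardinal \emph{uB-strong} (Definition \ref{def:uBstrong}). The notion is close to that of a strong cardinal cohering a pointclass, which occurs in the $\Theta$-regular hypothesis discussed in \cite{Sar}. Supercompact cardinals are also uB-strong.

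\begin{theorem}\label{thm:uB}
The conclusion of Theorem \ref{thm:main} holds if there is a proper class of Woodin cardinals and a uB-strong cardinal.
\end{theorem}

The proof has three steps. First we attach a pointclass $\Gamma_Z$ to each countable hull $Z$ and realize it as a derived model. The iteration is modelled on those of \cite{Iter} and \cite{MuSa}. Theirs act on models that are countable in a generic extension, and iterability or supercompactness is used to realize these models there. Each stage of ours lies in $V$, where countable closure suffices.

Second, we deduce that two hulls with the same trace on a fixed set of size $2^\kappa$ agree about the derived model. This asserts that a tree is wellfounded, so it remains true in generic extensions. It yields absolutely complementing trees for the theory of the derived model, uniformly in universally Baire parameters. This step generalizes the construction of complementing trees from a strong cardinal due to Woodin and Wilson \cite{Wil}.

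Third, the derived model may contain witnesses that no generic extension of $V$ contains. We remove them by cutting it at the least definable ordinal that bounds the universally Baire sets of all generic extensions.

Section \ref{sec:prelim} fixes notation and states the outside results that we use. Sections \ref{sec:rep}, \ref{sec:predict} and \ref{sec:sealing} carry out the three steps, and Section \ref{sec:sealing} ends with the proofs of the results above. Section \ref{sec:questions} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

From now on we assume that there is a proper class of Woodin cardinals. We identify $\R$ with $\omega^\omega$. Under this assumption the universally Baire sets are exactly the sets that are $\nu$-homogeneously Suslin for every $\nu$, and $L(C,\R)\vDash\AD^+$ for each such set $C$; see \cite{DMT,Lar}.

\subsection{Universally Baire families}

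\begin{definition}
A \emph{family} on an infinite ordinal $\eta$ is a set $A\subseteq\eta^\omega\times\R$ with the following property. For every cardinal $\nu$ there are trees $T,U$ on $\eta\times\omega\times\Ord$ such that $A=p[T]$, and $\Col(\omega,\nu)$ forces that $p[U]$ is the complement of $p[T]$. For $b\in\eta^\omega$, the \emph{section} $A_b$ is $\{x:(b,x)\in A\}$.
\end{definition}

As for sets of reals, the trees define a canonical extension of $A$ to each generic extension. We denote it by $A$ as well. It is again a family, so its sections are universally Baire. The trees for $\nu$ can be taken of size at most $2^{\nu+|\eta|}$. Hence ``$A$ is a family'' is a $\Pi_2$ statement.

\begin{lemma}\label{lem:sections}
Suppose $|\Po|\leq\eta$, $h\subseteq\Po$ is generic, and $C\in\Gi(V[h])$. Then $C=A_b$ for some family $A\in V$ on $\eta$ and some $b\in\eta^\omega\cap V[h]$.
\end{lemma}

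\begin{proof}
Let $\dot C$ be a name for $C$ which is forced to be universally Baire. Fix an enumeration $s\mapsto\ulcorner s\urcorner$ of $\omega^{<\omega}$, and let $\nu>\eta$ be inaccessible. It is forced that $\dot C$ has a $\nu$-complete homogeneity system. Its measures are lifts of measures of $V$, and there are at most $\eta$ possibilities for them. So there are $\nu$-complete measures $\langle\mu_\xi:\xi<\eta\rangle\in V$ and a nice name $\dot b_\nu$ such that $\dot C$ is forced to be the section at $\dot b_\nu$ of
\[A^\nu=\{(b,x):\langle\mu_{b(\ulcorner x\restriction n\urcorner)}:n<\omega\rangle\text{ is a wellfounded tower}\},\]
as this set is computed in the extension.

For each $\nu'<\nu$ there are trees in $V$ which project to $A^\nu$ and to its complement in all extensions by $\Col(\omega,\nu')$. This is the Martin--Solovay argument. The second tree searches for a failure to be a tower, or for a descending sequence in the direct limit. For the first, choose for each nice name for an illfounded tower a name for a sequence of measure one sets of $V$ with no thread. Fewer than $\nu$ sets occur as values. Intersect those that belong to $\mu_\xi$, and let the tree search for a thread through these intersections.

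There are only set many pairs $(A^\nu,\dot b_\nu)$, so some pair $(A,\dot b)$ occurs for a proper class of $\nu$. Then $A$ is a family and $C=A_{\dot b^h}$.
\end{proof}

We usually display one parameter $C$, or one pair $A,b$, where a finite tuple is allowed. This never affects the proofs. A real $x$ used as a parameter is identified with $\{x\}$, which is a section of the diagonal family on $\omega$.

\subsection{Sharps and derived models}

Let $\Gamma$ be a collection of sets of reals which contains the singleton of each real in $\bigcup\Gamma$. We write $L(\Gamma)$ for $L(\Gamma,\bigcup\Gamma)$. Its sharp exists, as there is a proper class of measurable cardinals. For $C\in\Gamma$ we write
\[\Gamma\sat\varphi[C]\]
if $L(\Gamma)\vDash\varphi[\Gamma,C,s]$, where $s$ is any increasing tuple of Silver indiscernibles of the right length. All sufficiently large cardinals are Silver indiscernibles. Every element of $L(\Gamma)$ is definable from $\Gamma$, indiscernibles and finitely many members of $\Gamma$. So a map $\Gamma\to\Gamma'$ that preserves $\sat$ extends to an elementary embedding $L(\Gamma)\to L(\Gamma')$ which sends the indiscernibles onto the indiscernibles in an order preserving way.

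Let $\kappa$ be a strong cardinal. Then $V_\kappa\prec_{\Sigma_2}V$. So $\kappa$ is a limit of Woodin cardinals, and $V_\kappa$ identifies its families correctly. For generic $G\subseteq\Col(\omega,{<}\kappa)$ put
\[\Hom^*=\{(A_b)^{V[G]}: A\in V_\kappa\text{ is a family and }b\in V[G]\}.\]
By Lemma \ref{lem:sections} this is the usual $\Hom^*$. It consists of the canonical extensions $C^*$ of the sets $C\in\Gi(V[G\restriction\beta])$, for $\beta<\kappa$. Woodin's derived model theorem \cite{DMT} gives $L(\Hom^*)\vDash\AD^+$.

Let $\Th_\kappa$ be the set of tuples $(\Po,p,A,\dot b,\varphi)\in V_\kappa$ such that $A$ is a family on some $\eta$, $\dot b$ is a $\Po$-name for an element of $\eta^\omega$, and
\[(p,\emptyset)\Vdash_{\Po\times\Col(\omega,<\kappa)}\ \Hom^*\sat\varphi[A_{\dot b}].\]
The collapse is homogeneous. So for densely many $p\in\Po$, either the tuple for $\varphi$ or the tuple for $\neg\varphi$ belongs to $\Th_\kappa$.

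We need the standard criterion for symmetric extensions.

\begin{fact}[{see \cite[Section 3.1]{Lar}}]\label{fact:sym}
Let $N_0\subseteq N_1\subseteq\cdots$ be transitive models of $\ZFC$, and let $\gamma$ be inaccessible in $N_0$. Suppose each $N_{n+1}$ is an extension of $N_n$ by a poset of size $<\gamma$, and each ordinal below $\gamma$ is countable in some $N_n$. Then in a generic extension there is an $N_0$-generic $G\subseteq\Col(\omega,{<}\gamma)$ with $\R^{N_0[G]}=\bigcup_n\R^{N_n}$.
\end{fact}

\subsection{Countable hulls}

Let $X\prec V_\chi$ be countable and $\Po\in X$. A filter $H$ on $\Po\cap X$ is \emph{$X$-generic} if it meets every dense subset of $\Po$ that lies in $X$. If $\dot b\in X$ names an element of $\eta^\omega$, then $\dot b^H\in(X\cap\eta)^\omega$ is the sequence decided by the conditions in $H$.

\begin{fact}[Neeman \cite{Nee}, Martin and Steel \cite{IT}]\label{fact:gen}
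Let $\chi$ be inaccessible and let $X\prec V_\chi$ be countable. Suppose $\alpha<\delta$ are in $X$, $\delta$ is Woodin, $H$ is $X$-generic for $\Po\in X\cap V_\alpha$, and $x\in\R$. Then there are a countable $X'$ and a filter $K$ such that
\begin{enumerate}
\item $X\subseteq X'\prec V_\chi$ and $X'\cap V_\alpha=X\cap V_\alpha$;
\item $H\times K$ is $X'$-generic for $\Po\times\Col(\omega,\delta)$;
\item $x=\dot x^{H\times K}$ for some name $\dot x\in X'$.
\end{enumerate}
\end{fact}

Indeed, Neeman's theorem gives an iteration tree of length $\omega$ on the transitive collapse of $X$, above the image of $\alpha$, which makes $x$ generic along every cofinal wellfounded branch. The Martin--Steel theorem gives a cofinal branch whose model is realized in $V_\chi$, and $X'$ is the range of the realization. The two theorems are combined in this way in \cite{STF}.

\subsection{uB-strong cardinals}

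A \emph{$\kappa$-embedding} is an extender ultrapower embedding $j:V\to M$ with critical point $\kappa$ such that $M$ is closed under $\omega$-sequences, and every element of $M$ has the form $j(f)(u)$ with $u\in j(V_\kappa)$. Note that $V_{\kappa+1}\subseteq j(V_\kappa)$.

\begin{definition}\label{def:uBstrong}
A $\kappa$-embedding $j:V\to M$ is \emph{$\alpha$-good} if $V_\alpha\subseteq j(V_\kappa)$ and every family in $V_\alpha$ is a family of $M$. The cardinal $\kappa$ is \emph{uB-strong} if for every $\alpha$ there is an $\alpha$-good $\kappa$-embedding.
\end{definition}

\begin{lemma}\label{lem:SRS}
\begin{enumerate}
\item Let $\alpha>\kappa$ be a limit ordinal. Suppose $j:V\to M$ has critical point $\kappa$, $V_{\alpha+1}\subseteq j(V_\kappa)$, and every family in $V_\alpha$ is a family of $M$. Then some extender in $V_{\alpha+\omega}$ gives an $\alpha$-good $\kappa$-embedding.
\item If there is a proper class of strong cardinals and $\kappa$ reflects the class of strong cardinals, then $\kappa$ is uB-strong.
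\item Every supercompact cardinal is uB-strong.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), derive the extender with support $V_{\alpha+1}$. Its ultrapower is closed under $\omega$-sequences, because an $\omega$-sequence from $V_{\alpha+1}$ is coded by one element of $V_{\alpha+1}$. The factor map into $M$ is elementary and fixes $V_{\alpha+1}$ pointwise, so every family in $V_\alpha$ is a family of the ultrapower.

For (2), given $\alpha$ take a strong $\mu>\alpha+1$, and $j:V\to M$ with $V_\mu\subseteq j(V_\kappa)$ such that $\mu$ is strong in $M$. Then $V_\mu$ is $\Sigma_2$-elementary in both $V$ and $M$. So the two models have the same families in $V_\mu$, and (1) applies.

For (3), take $j$ to be $|V_{\alpha+1}|$-supercompact. If $A\in V_\alpha$ is a family on $\eta$, then $j\restriction\eta\in M$ and $A=\{(b,x):(j\circ b,x)\in j(A)\}$. So $A$ is a family of $M$, and (1) applies.
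\end{proof}

\section{Derived model representation of $\Gamma_Z$}\label{sec:rep}

In this section $\kappa$ is any strong cardinal. Fix an inaccessible $\theta$ above a measurable cardinal above $\kappa$. Fix $Q\prec V_\theta$ with $V_{\kappa+1}\subseteq Q$ and $|Q|=2^\kappa$. Let $Z\prec Q$ be countable with $\kappa\in Z$. Note that $\Th_\kappa\in Z$, since it is definable in $V_\theta$ from $\kappa$.

For a $\kappa$-embedding $j$ and a countable nonempty $a\subseteq j(V_\kappa)$, put
\[\Hull(j,a)=\{j(f)(\vec u): n<\omega,\ f\in Z,\ f:(V_\kappa)^n\to V_\theta,\ \vec u\in a^n\}.\]
By \L o\'s's theorem this is a countable elementary substructure of $j(V_\theta)$. It is the least one that contains $j[Z]\cup a$.

\begin{definition}
A \emph{$Z$-node} is a pair $(j,Y)$, where $j:V\to M$ is a $\kappa$-embedding, $Y=\Hull(j,a)$ for some $a$, $\kappa\in Y$, and
\begin{equation}\label{eq:trace}
Y\cap V_{\kappa+1}\subseteq Z.
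\end{equation}
Let $\Gamma(j,Y)$ be the collection of sections $A_b$, where $A\in Y\cap j(V_\kappa)$ is a family of $M$ on some $\eta$ and $b\in(Y\cap\eta)^\omega$. Let $\Gamma_Z$ be the union of $\Gamma(j,Y)$ over all $Z$-nodes.
\end{definition}

Since $M$ is closed under $\omega$-sequences, $Y$ and all such $b$ belong to $M$. Also, $Y=\Hull(j,Y\cap j(V_\kappa))$. The purpose of (\ref{eq:trace}) is that any node can be placed on top of any other without disturbing it.

\begin{lemma}\label{lem:amal}
Let $(j,Y)$ and $(j',Y')$ be $Z$-nodes, with $j:V\to M$ and $j':V\to M'$. Put $i=j(j'):M\to j(M')$ and $k=i\circ j=j\circ j'$. Then there is a $Z$-node $(k,Y'')$ such that
\begin{enumerate}
\item $i[Y]\subseteq Y''$ and $j(\kappa)\in Y''$;
\item $Y''\cap j(V_\kappa)=Y\cap j(V_\kappa)$;
\item $\Gamma(j',Y')\subseteq\Gamma(k,Y'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $k$ is a $\kappa$-embedding, and $i$ has critical point $j(\kappa)$. Let $a=Y\cap j(V_\kappa)$ and $a'=Y'\cap j'(V_\kappa)$, and set
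\[Y''=\Hull(k,a\cup j[a']).\]
For $\vec u$ from $a$ we have $i(j(f)(\vec u))=k(f)(\vec u)$. Also $\kappa\in a'$. This gives (1), and $a\subseteq Y''$.

For (2), suppose $y=k(f)(\vec u,j(\vec v))\in j(V_\kappa)$, with $f\in Z$, $\vec u$ from $a$ and $\vec v$ from $a'$. For tuples $\vec t$ from $V_\kappa$ define
\[g(\vec t)=\begin{cases}j'(f)(\vec t,\vec v)&\text{if this value is in }V_\kappa,\\ \emptyset&\text{otherwise.}\end{cases}\]
Then $g\in Y'\cap V_{\kappa+1}$, so $g\in Z$ by (\ref{eq:trace}) for $Y'$. Apply $j$ to the definition of $g$. Since $j(j'(f))=k(f)$, we get $j(g)(\vec u)=y$. Hence $y\in Y$. This proves (2). As $V_{\kappa+1}\subseteq j(V_\kappa)$, it also proves (\ref{eq:trace}) for $Y''$.

For (3), let $B_c\in\Gamma(j',Y')$. Then $j(B)\in j[a']$ is a family of $j(M')$, and $j(c)=j\circ c$ is a sequence from $Y''$. Since $j$ fixes sets of reals, $j(B)_{j(c)}=j(B_c)=B_c$.
\end{proof}

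The next theorem says that every node computes the theory of the one pointclass $\Gamma_Z$.

\begin{theorem}\label{thm:rep}
Let $(j,Y)$ be a $Z$-node, with $j:V\to M$. Suppose $\Po,A,\dot b\in Y\cap j(V_\kappa)$, where $A$ is a family of $M$ on $\eta$ and $\dot b$ is a $\Po$-name for an element of $\eta^\omega$. Let $H\in V$ be $Y$-generic for $\Po$. Then $\bigcup\Gamma_Z=\R$, and for every $\varphi$,
\[\Gamma_Z\sat\varphi[A_{\dot b^H}]\iff(\Po,p,A,\dot b,\varphi)\in j(\Th_\kappa)\text{ for some }p\in H.\]
\end{theorem}

\begin{proof}
Pass to a generic extension in which $\R^V$ and $\Gamma_Z$ are enumerated as $\langle x_n:n<\omega\rangle$ and $\langle C_n:n<\omega\rangle$. We construct $Z$-nodes $(j_n,Y_n)$ with $j_n:V\to M_n$, posets $\Po_n\in Y_n\cap j_n(V_\kappa)$, and $Y_n$-generic filters $H_n$ for $\Po_n$. Each finite stage will be in $V$. We start with $(j,Y)$, $\Po$ and $H$.

Given stage $n$, choose a node $(j',Y')$ with $C_n\in\Gamma(j',Y')$. Lemma \ref{lem:amal} gives $i_n:M_n\to M_{n+1}$, $j_{n+1}=i_n\circ j_n$ and a node $(j_{n+1},Y'')$. By clause (2) of that lemma, $H_n$ is $Y''$-generic. Write $C_n=B_c$, where $B\in Y''\cap j_{n+1}(V_\kappa)$ is a family on some $\xi$ and $c\in(Y''\cap\xi)^\omega$.

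Choose $K_0$ so that $H_n\times K_0$ is $Y''$-generic for $\Po_n\times\Col(\omega,\xi)$. It gives a surjection $e:\omega\to Y''\cap\xi$, and $c=e\circ r$ for some real $r$. Take $\alpha<\delta<j_{n+1}(\kappa)$ in $Y''$, with $\alpha>\max(\xi,j_n(\kappa))+\omega$ and $\delta$ Woodin in $M_{n+1}$. In $M_{n+1}$, apply Fact \ref{fact:gen} to $Y''$, $H_n\times K_0$ and a real coding $(r,x_n)$. Call the resulting hull and filter $Y^*$ and $K$. Set
\begin{gather*}
Y_{n+1}=\Hull(j_{n+1},Y^*\cap j_{n+1}(V_\kappa)),\\
\Po_{n+1}=\Po_n\times\Col(\omega,\xi)\times\Col(\omega,\delta),\qquad H_{n+1}=H_n\times K_0\times K.
\end{gather*}
Then $Y''\subseteq Y_{n+1}\subseteq Y^*$. So $Y_{n+1}$ agrees with $Y^*$ on $j_{n+1}(V_\kappa)$, and with $Y''$ below rank $\alpha$. It follows that $(j_{n+1},Y_{n+1})$ is a node, that $H_{n+1}$ is $Y_{n+1}$-generic, and that:
\begin{itemize}
\item[(a)] $i_n$ has critical point $j_n(\kappa)$, and $i_n[Y_n]\subseteq Y_{n+1}$;
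\item[(b)] $Y_{n+1}\cap j_n(V_\kappa)=Y_n\cap j_n(V_\kappa)$;
\item[(c)] $\Po_{n+1}$ collapses $j_n(\kappa)$;
\item[(d)] $x_n$ and $c$ are the values under $H_{n+1}$ of names in $Y_{n+1}$.
\end{itemize}

Let $j_\omega:V\to M_\omega$ be the direct limit. It is wellfounded, by the usual argument for linear iterations, which does not require the whole iteration to be in $V$. Namely, fix $\zeta$ such that all extenders used lie in the images of $V_\zeta$. Illfoundedness of such an iteration below the image of an ordinal $\beta$ amounts to a branch through a tree in $V$. If $\beta$ were least for which this tree has a branch, some model on that branch would see that its version of the tree has a branch for an ordinal less than the image of $\beta$. This contradicts elementarity.

Let $Y_\omega\prec j_\omega(V_\theta)$ be the union of the images of the $Y_n$. By (a) and (b),
\[Y_\omega\cap j_\omega(V_\kappa)=\bigcup_n\,(Y_n\cap j_n(V_\kappa))\quad\text{and}\quad Y_\omega\cap j_n(V_\kappa)=Y_n\cap j_n(V_\kappa).\]
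Let $\pi:N\to Y_\omega$ be the inverse of the transitive collapse, and let $\gamma=\pi^{-1}(j_\omega(\kappa))$. Each $\pi^{-1}[H_n]$ is generic over $N$; let $N_n$ be the extension. A real of $N_n$ is the value under $H_n$ of a name in $Y_n$, so it lies in $V$. By (d), $\bigcup_n\R^{N_n}=\R^V$. By (c) and Fact \ref{fact:sym}, there is an $N_0$-generic $G\subseteq\Col(\omega,{<}\gamma)$ with $\R^{N_0[G]}=\R^V$.

We claim that the $\Hom^*$ of $N_0[G]$ is $\Gamma_Z$. A member of it has the form $\bar B_{\bar c}$, where $\bar B\in V_\gamma^N$ is a family of $N$. The sequence $\bar c$ is coded over $N$ by a real, so it lies in some $N_m$. Put $B=\pi(\bar B)$ and $c=\pi\circ\bar c$. For large $m$, $B\in Y_m\cap j_m(V_\kappa)$ is a family of $M_m$, and $c\in V$ is a sequence from $Y_m$. So $B_c\in\Gamma(j_m,Y_m)$.

We check that $\bar B_{\bar c}=B_c$. Let $x\in\R^V$, and increase $m$ so that $x\in N_m$. Take trees $\bar T,\bar U\in V_\gamma^N$ for $\bar B$ whose projections are complements in $N_m$. For large $l$, $\pi(\bar T)$ and $\pi(\bar U)$ are trees in $M_l$ projecting to $B$ and its complement. The map $\pi$ sends a branch of $\bar T$ above $(\bar c,x)$ to a branch of $\pi(\bar T)$ above $(c,x)$, and similarly for $\bar U$. Since $(c,x)\in M_l$, absoluteness gives $x\in\bar B_{\bar c}$ iff $x\in B_c$. Thus $\Hom^*\subseteq\Gamma_Z$. By (d) and the same computation, each $C_n$ is in $\Hom^*$. This proves the claim.

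The model $N$ has a measurable cardinal above $\gamma$. It is iterable by the corresponding normal measure, because it embeds into $j_\omega(V_\theta)$. So the small generic extension $N_0[G]$ computes the sharp of $\Gamma_Z$ correctly.

Finally, the embedding $M_0\to M_\omega$ fixes the tuple $(\Po,p,A,\dot b,\varphi)$. So if $p\in H$ and this tuple is in $j(\Th_\kappa)$, its preimage under $\pi$ is in $(\Th_\gamma)^N$. Then $\Gamma_Z\sat\varphi[A_{\dot b^H}]$. The same holds for $\neg\varphi$, and one of the two cases occurs since $H$ is $Y$-generic.
\end{proof}

\section{Trees for the theory of the derived model}\label{sec:predict}

From now on $\kappa$ is uB-strong, and $\theta$ and $Q$ are as in Section \ref{sec:rep}.

\begin{lemma}\label{lem:hull}
Let $j$ be an $\alpha$-good $\kappa$-embedding. Let $\Po,A,\dot b\in V_\alpha$, where $A$ is a family on $\eta$ and $\dot b$ is a $\Po$-name for an element of $\eta^\omega$. Let $\chi$ be inaccessible, and let $X\prec V_\chi$ be countable and contain $\kappa,Q,\Po,A,\dot b$ and the extender of $j$. Let $H$ be $X$-generic for $\Po$, and put $Z=X\cap Q$. Then
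\[\Gamma_Z\sat\varphi[A_{\dot b^H}]\iff(\Po,p,A,\dot b,\varphi)\in j(\Th_\kappa)\text{ for some }p\in H.\]
\end{lemma}

\begin{proof}
We have $Z\prec Q$. Let $Y=\Hull(j,X\cap j(V_\kappa))$. The extender of $j$ is in $X$, so $Y\subseteq X$. Hence $Y\cap j(V_\kappa)=X\cap j(V_\kappa)$, and $Y\cap V_{\kappa+1}\subseteq X\cap Q=Z$. So $(j,Y)$ is a $Z$-node and $H$ is $Y$-generic. By goodness, $A$ is a family of the target model of $j$. Now apply Theorem \ref{thm:rep}.
\end{proof}

The left side of this equivalence depends only on $X\cap Q$ and the sequence $\dot b^H$. It does not depend on $j$ or on the rest of $X$.

Let $W=V[h]$, where $h\subseteq\Po$ is generic. Say that $j:V\to M$ is \emph{good for $\Po$} if it is $\alpha$-good for some $\alpha\geq\mathrm{rank}(\Po)+|\Po|+\omega$. Then $M[h]$ and $W$ have the same reals. By Lemma \ref{lem:sections}, each $C\in\Gi(W)$ is a section $A_b$ of a family $A$ of both $V$ and $M$. The trees of $M$ and of $V$ define the same extension of $A$ to $W$, by absoluteness. So $C$ is universally Baire in $M[h]$, and it has a canonical extension $C^*$ to the derived model of $M[h]$ at $j(\kappa)$.

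\begin{definition}
$W$ \emph{predicts} $\varphi[C]$ if $\Hom^*\sat\varphi[C^*]$ holds in the derived model of $M[h]$ at $j(\kappa)$, where $j:V\to M$ is good for $\Po$.
\end{definition}

If $C=A_{\dot b^h}$ and $j$ is $\alpha$-good for a large enough $\alpha$, this says that $(\Po,p,A,\dot b,\varphi)\in j(\Th_\kappa)$ for some $p\in h$.

The definition is independent of $j$. For suppose some $p$ forces opposite answers for two good embeddings. Take $X$ containing both extenders, and an $X$-generic $H$ containing $p$. Applying Lemma \ref{lem:hull} to each embedding gives a contradiction.

Next let $W'=V[h']$ be a generic extension of $W$, and take $j$ to be $\alpha$-good for a large $\alpha$. Then $M[h']$ is an extension of $M[h]$ by a poset of size $<j(\kappa)$. So a derived model of $M[h']$ at $j(\kappa)$ is also one of $M[h]$. Hence
\begin{equation}\label{eq:inv}
W\text{ predicts }\varphi[C]\iff W'\text{ predicts }\varphi[C],
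\end{equation}
where on the right $C$ stands for its canonical extension. In particular, the prediction does not depend on how $W$ is presented as an extension of $V$.

\begin{lemma}\label{lem:trees}
Let $W$ be a generic extension in which $(2^\kappa)^V$ is countable. Let $A\in V$ be a family on $\eta$, $\varphi$ a formula and $\nu$ a cardinal. Then there are trees $S,S'\in W$ on $\eta\times\Ord$ such that, in every extension $W'$ of $W$ by a poset of size at most $\nu$,
\[p[S]=\{b\in\eta^\omega:W'\text{ predicts }\varphi[A_b]\}\quad\text{and}\quad p[S']=\eta^\omega\setminus p[S].\]
\end{lemma}

\begin{proof}
Increase $\nu$ so that every such $W'$ has a generic extension $V[k]$, where $k$ is $V$-generic for $\Po=\Col(\omega,\nu)$. In $V$, fix an $\alpha$-good $j$ with $\alpha$ much larger than $\nu$ and $\eta$, and a large inaccessible $\chi$.

In any outer model, a \emph{certificate} for $(\varphi,b)$ is a triple $(X,H,\dot b)$ such that
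\begin{itemize}
\item $X\prec (V_\chi)^V$ is countable and contains $\kappa,Q,\Po,A$ and the extender of $j$;
\item $H$ is $X$-generic for $\Po$, $\dot b\in X\cap V_\alpha$, and $\dot b^H=b$;
\item $(\Po,p,A,\dot b,\varphi)\in j(\Th_\kappa)$ for some $p\in H$.
\end{itemize}
Certificates can be built by finite approximations, using Skolem functions for $V_\chi$. The set $Q$ is countable in $W$. Let $S\in W$ be the tree of attempts to build $b$ together with a certificate for $(\varphi,b)$ in which $Q\subseteq X$. Define $S'$ in the same way from $\neg\varphi$.

We claim that $p[S]\cap p[S']=\emptyset$ in all outer models of $W$. Otherwise, in some outer model there are $b$ and certificates $(X,H,\dot b)$ for $(\varphi,b)$ and $(X',H',\dot b')$ for $(\neg\varphi,b)$ with
\[X\cap Q=X'\cap Q.\]
The tree of attempts to build such objects belongs to $V$, since it needs no enumeration of $Q$. By absoluteness there are such objects in $V$. Let $Z=X\cap Q=X'\cap Q$. Lemma \ref{lem:hull} gives both $\Gamma_Z\sat\varphi[A_b]$ and $\Gamma_Z\sat\neg\varphi[A_b]$, a contradiction.

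Now suppose $W'$ predicts $\varphi[A_b]$, and take $V[k]\supseteq W'$ as above. By (\ref{eq:inv}), $b=\dot b^k$ for a name $\dot b\in V_\alpha$ such that $(\Po,p,A,\dot b,\varphi)\in j(\Th_\kappa)$ for some $p\in k$. In $V[k]$, choose a countable $X\prec(V_\chi)^V$ containing all these objects and all elements of $Q$, and closed under a function that picks a member of $k$ from each dense set. Then $(X,k\cap X,\dot b)$ is a certificate. So $b\in p[S]$ in $V[k]$, and hence in $W'$. In the same way, $b\in p[S']$ if $W'$ predicts $\neg\varphi[A_b]$. Together with the claim, this proves the lemma.
\end{proof}

A real witness to a prediction might, on the face of it, be generic only over the ultrapower. The next lemma finds one in a generic extension of $V$.

\begin{lemma}\label{lem:reals}
Suppose $W$ predicts $(\exists x\in\R)\,\varphi[C,x]$. Then there are a generic extension $W'$ of $W$ and a real $x\in W'$ such that $W'$ predicts $\varphi[C,x]$.
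\end{lemma}

\begin{proof}
Write $W=V[h]$ with $h\subseteq\Po$, and $C=A_{\dot b^h}$. Let $p\in h$ force the prediction. Choose $\beta>\theta$ with $\Po,A,\dot b\in V_\beta$, a Woodin cardinal $\delta>\beta$, and an $\alpha$-good $j$ with $\alpha$ much larger than $\delta$.

Let $p'\leq p$. Work in $V$. Take $X$ as in Lemma \ref{lem:hull} with $p',\beta,\delta\in X$, and an $X$-generic $H$ containing $p'$. Put $Z=X\cap Q$. By Lemma \ref{lem:hull} there is a real $x$ with $\Gamma_Z\sat\varphi[A_{\dot b^H},x]$.

Fact \ref{fact:gen} gives $X'\supseteq X$ with $X'\cap V_\beta=X\cap V_\beta$, an $X'$-generic $H\times K$, and a nice name $\dot x\in X'$ for $x$. In particular $X'\cap Q=Z$. Apply Lemma \ref{lem:hull} to $X'$ and $\Po\times\Col(\omega,\delta)$. We get $(q,r)\in H\times K$, with $q\leq p'$, which forces that $\varphi[A_{\dot b},\dot x]$ is predicted.

So the conditions $q$ for which there are such $r$ and $\dot x$ are dense below $p$. One of them is in $h$. Let $W'$ be the extension of $W$ by $\Col(\omega,\delta)$ below the corresponding $r$.
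\end{proof}

\section{Sealing and Partial Tower Sealing}\label{sec:sealing}

The predicted theory is invariant under forcing, but it need not be the theory of $L(\Gi(W))$. The derived model could have a witness whose Wadge rank is above every universally Baire set of every generic extension of $V$. We now cut the derived model below all such witnesses.

For $B\in\Hom^*$, let $w(B)$ be its Wadge rank in $L(\Hom^*)$, where a set and its complement get the same rank. Thus $w(B)\leq w(B')$ iff $B$ is a continuous preimage of $B'$ or of its complement. Let $o=\sup\{w(B)+1:B\in\Hom^*\}$.

An \emph{ordinal term} $\tau$ is a definition in $L(\Hom^*)$ of an ordinal $\tau[C]\leq o$, from $\Hom^*$, parameters $C\in\Hom^*$ and indiscernibles. Its value lies below the first indiscernible, so it does not depend on which indiscernibles are used.

\begin{definition}
Let $W$ be a generic extension of $V$, $\tau$ an ordinal term and $C\in\Gi(W)$. The pair $(\tau,C)$ is a \emph{bound} in $W$ if every generic extension $W'$ of $W$ predicts $w(B)<\tau[C]$ for all $B\in\Gi(W')$.
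\end{definition}

The term for $o$ gives a bound in $V$. A bound in $W$ remains a bound in every generic extension of $W$.

\begin{lemma}\label{lem:min}
There are a generic extension $W_0$ of $V$ and a bound $(\tau_0,C_0)$ in $W_0$ with the following property. If $W$ is a generic extension of $W_0$ and $(\tau,C)$ is a bound in $W$, then $W$ predicts $\tau_0[C_0]\leq\tau[C]$.
\end{lemma}

\begin{proof}
Suppose not. Then any bound, in any generic extension, is predicted to exceed some bound in a further extension. A given poset has only set many nice names for bounds, and every poset is absorbed by a large collapse. So we can choose cardinals $\nu_0<\nu_1<\cdots$ with the following property. If $\langle k_n:n<\omega\rangle$ is generic for the finite support product of the $\Col(\omega,\nu_n)$, then every bound in $V[k_0,\dots,k_n]$ is predicted to exceed some bound in $V[k_0,\dots,k_{n+1}]$.

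In the full extension we get pairs $(\tau_n',C_n')$ such that $\tau'_{n+1}[C'_{n+1}]<\tau'_n[C'_n]$ is predicted for every $n$, by (\ref{eq:inv}). All predictions of this extension are true in a single derived model, and that model is wellfounded. This is a contradiction.
\end{proof}

Fix a poset $\Po_0$ and a condition which forces that the extension is as in Lemma \ref{lem:min}. Put
\[\lambda=2^\kappa+2^{|\Po_0|}.\]
Let $W$ be any generic extension of $V$ in which $\lambda$ is countable. Then $W$ contains a $V$-generic filter on $\Po_0$ through that condition. So $W$ is a generic extension of some $W_0$ as in the lemma. Fix $(\tau_0,C_0)$, and in the derived model define
\[\Delta=\{B\in\Hom^*:w(B)<\tau_0[C_0^*]\}.\]
Since $(\tau_0,C_0)$ is a bound, $C^*\in\Delta$ for every $C\in\Gi(W)$. It follows that $\Delta$ contains all singletons of reals of the derived model.

\begin{lemma}\label{lem:witness}
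Let $C\in\Gi(W)$, and suppose $W$ predicts $(\exists B\in\Delta)\,\varphi[C,B]$. Then there is $B\in\Gi(W)$ such that $W$ predicts $\varphi[C,B]$.
\end{lemma}

\begin{proof}
Let $\tau[C]$ be the least Wadge rank of a set $B\in\Hom^*$ satisfying $\varphi[C,B]$. Then $W$ predicts $\tau[C]<\tau_0[C_0]$. By Lemma \ref{lem:min}, $(\tau,C)$ is not a bound in $W$. So there are a generic extension $W'$ of $W$ and $B'\in\Gi(W')$ such that $W'$ predicts $\tau[C]\leq w(B')$.

Thus $W'$ predicts that some real codes a continuous function $f$ such that $f^{-1}[B']$ or its complement is a witness. By Lemma \ref{lem:reals}, such a real exists in a generic extension $W''$ of $W'$. Continuous preimages and complements commute with canonical extensions. So there is $B''\in\Gi(W'')$ such that $W''$ predicts $\varphi[C,B'']$.

By Lemma \ref{lem:sections}, write $C=A_b$ and $B''=A'_{b'}$, where $A,A'\in V$ are families, $b\in W$ and $b'\in W''$. Let $S\in W$ be the tree of Lemma \ref{lem:trees} for $A,A'$ and $\varphi$, with $\nu$ at least the size of a poset leading from $W$ to $W''$. Then $(b,b')\in p[S]$ in $W''$. The tree $S$ and the sequence $b$ are in $W$. So by absoluteness there is $b''\in W$ with $(b,b'')\in p[S]$. The set $B=A'_{b''}$ is as required.
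\end{proof}

For a formula $\varphi$, let $\varphi^\Delta[C,C_0]$ be the formula which says, in $L(\Hom^*)$, that $L(\Delta)\vDash\varphi[\Delta,C,s]$, where $s$ is a tuple of indiscernibles.

\begin{lemma}\label{lem:truth}
For all $C\in\Gi(W)$ and all $\varphi$,
\[\Gi(W)\sat\varphi[C]\iff W\text{ predicts }\varphi^\Delta[C,C_0].\]
\end{lemma}

\begin{proof}
Write $W=V[h]$, and take $j:V\to M$ good for the poset of $h$. Force over $W$ with $\Col(\omega,{<}j(\kappa))$, and form the derived model $L(\Hom^*)$ of $M[h]$. Let $\mathcal H$ be the class of elements of $L(\Delta)$ that are definable in $L(\Delta)$ from $\Delta$, Silver indiscernibles of $L(\Hom^*)$, and sets $C^*$ with $C\in\Gi(W)$.

We verify the Tarski--Vaught criterion for $\mathcal H\prec L(\Delta)$. Suppose $L(\Delta)\vDash\exists y\,\psi(y,\Delta,C^*,s)$. Every element of $L(\Delta)$ is ordinal definable there from $\Delta$ and finitely many members of $\Delta$. So there is a finite tuple $\vec B$ from $\Delta$ such that some witness $y$ is ordinal definable from $\Delta$ and $\vec B$. By Lemma \ref{lem:witness}, applied once for each coordinate, we may take $\vec B$ to consist of sets $B^*$ with $B\in\Gi(W)$. The least witness in the canonical wellorder of the sets ordinal definable from $\Delta$ and $\vec B$ then belongs to $\mathcal H$.

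Applying Lemma \ref{lem:witness} to the definition of a member of $\mathcal H\cap\Delta$, we see that
\[\mathcal H\cap\Delta=\{C^*:C\in\Gi(W)\}.\]
Every real of $W$ is in $\mathcal H$. Conversely, if $x\in\mathcal H$ is a real, then $\{x\}=C^*$ for some $C\in\Gi(W)$. By absoluteness $C$ is nonempty, so $x\in W$.

Therefore the transitive collapse of $\mathcal H$ sends $C^*$ to $C$, sends $\Delta$ to $\Gi(W)$, and has range $L(\Gi(W))$. Every sufficiently large cardinal $\nu$ is a Silver indiscernible of $L(\Hom^*)$ with $\nu$ many indiscernibles below it. So the collapse fixes $\nu$. These cardinals are also Silver indiscernibles of $L(\Gi(W))$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uB}]
Let $\lambda$ be as above, and let $W$ be any generic extension in which $\lambda$ is countable. Lemma \ref{lem:truth} holds in $W$ and in all its generic extensions, with the same pair $(\tau_0,C_0)$. Write $C_0$ as a section of a family of $V$, and fix the corresponding coordinate in the trees of Lemma \ref{lem:trees}. We obtain the following.
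\begin{itemize}
\item[$(*)$] For every family $A\in V$, formula $\varphi$ and cardinal $\nu$ there are trees $S,S'\in W$ such that, in every extension $W'$ of $W$ by a poset of size at most $\nu$, $p[S]=\{b:\Gi(W')\sat\varphi[A_b]\}$ and $p[S']$ is its complement.
\end{itemize}
The model $W$ is arbitrary. So it is enough to check the clauses of Definitions \ref{def:sealing} and \ref{def:PTS} for $W$ itself.

A set of reals in $L(\Gi(W))$ has the form $\{x:\Gi(W)\sat\varphi[A_b,x]\}$, with $A\in V$ and $b\in W$. By $(*)$, with the coordinate $b$ fixed, it is universally Baire in $W$. Since $L(B,\R)\vDash\AD^+$ for every universally Baire $B$, it follows that $L(\Gi(W))\vDash\AD^+$. This gives clause (1) of both definitions.

Let $W'$ be a generic extension of $W$. By Lemma \ref{lem:truth} and (\ref{eq:inv}), canonical extension is a map $\Gi(W)\to\Gi(W')$ that preserves $\sat$. It extends to an elementary embedding $L(\Gi(W))\to L(\Gi(W'))$. This gives clause (2) of Sealing.

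Finally, let $\delta$ be Woodin in $W$, let $G\subseteq\mathbb Q_{<\delta}$ be $W$-generic, and let $j_G:W\to M_G$ be the generic embedding. The model $M_G$ is wellfounded and closed under $\omega$-sequences in $W[G]$ \cite{Lar}. Let $C\in\Gi(W[G])$. Write $C=A_b$, with $A\in V$ and $b\in W[G]$, and put $b'=j_G\circ b\in M_G$. Regard $A$ as a family of $W$, and take trees $T,U\in W$ for it whose projections are complements in $W[G]$. The map $j_G$ sends a branch of $T$ above $(b,x)$ to a branch of $j_G(T)$ above $(b',x)$, and likewise for $U$. Hence
\[C=j_G(A)_{b'}\in j_G(\Gi(W)).\]

Suppose $\Gi(W[G])\sat\varphi[C]$, and let $S$ be given by $(*)$ with $\nu=\delta$. Then $b\in p[S]$, so $b'\in p[j_G(S)]$. By absoluteness this holds in $M_G$. In $W$, every $c\in p[S]$ satisfies $\Gi(W)\sat\varphi[A_c]$. By the elementarity of $j_G$, and because $M_G$ computes sharps correctly,
\[j_G(\Gi(W))\sat\varphi[C].\]
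So the inclusion of $\Gi(W[G])$ in $j_G(\Gi(W))$ preserves $\sat$. Its extension to $L(\Gi(W[G]))$ is the embedding $l$ of Definition \ref{def:PTS}.
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:uB} and Lemma \ref{lem:SRS}(2).

For the corollary we use the following result. Let $T_0$ be the theory $\ZFC+{}$``there is a proper class of Woodin cardinals, and the class of measurable cardinals is stationary''. The statement $\LSA$-over-uB says that every generic extension has a set $A\subseteq\R$ such that $L(A,\R)\vDash\LSA$ and the Suslin, co-Suslin sets of $L(A,\R)$ are the universally Baire sets.

\begin{fact}[Sargsyan and Trang, the main theorem of \cite{Exact}]\label{fact:ST}
There is a wellfounded model of $T_0+{}$Sealing if and only if there is a wellfounded model of $T_0+\LSA$-over-uB.
\end{fact}

\begin{proof}[Proof of Corollary \ref{cor:con}]
Let $\kappa$ be a strong cardinal reflecting the class of strong cardinals, and let $\mu>\kappa$ be strong. Then $\mu$ is a limit of Woodin cardinals, and the measurable cardinals are stationary in $\mu$. So $V_\mu\vDash T_0$. The model $V_\mu$ identifies its families correctly, and by Lemma \ref{lem:SRS} it contains an extender giving an $\alpha$-good $\kappa$-embedding for each $\alpha<\mu$. So $\kappa$ is uB-strong in $V_\mu$.

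Let $N$ be the transitive collapse of a countable elementary substructure of $V_\mu$. By Theorem \ref{thm:uB}, some generic extension $N[g]$ satisfies Sealing, and Partial Tower Sealing at every Woodin cardinal. Set forcing preserves $T_0$, so $N[g]\vDash T_0$. By Fact \ref{fact:ST} there is a transitive model of $\LSA$-over-uB, and it contains a transitive model of $\LSA$.
\end{proof}

The proof shows that the conclusion of the corollary already follows from a proper class of Woodin cardinals and a uB-strong cardinal with one strong cardinal above it.

\section{Questions}\label{sec:questions}

We have proved only an upper bound. A matching lower bound would translate the hybrid mice of \cite{Exact} into strong cardinals.

\begin{question}
Over $T_0$, is Sealing equiconsistent with the existence of a uB-strong cardinal?
\end{question}

The cardinal $\lambda$ comes from the minimization in Lemma \ref{lem:min}, and our argument gives no explicit value for it. For a supercompact $\kappa$, Woodin's theorem gives $\lambda=2^\kappa$.

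\begin{question}
Suppose there is a proper class of Woodin cardinals and $\kappa$ is uB-strong. Does Sealing hold after collapsing $2^\kappa$?
\end{question}

Finally, we have not shown that the inclusion $\Gi(W[G])\subseteq j_G(\Gi(W))$ is an equality. So the conjecture of \cite{PTS} on full Tower Sealing is not decided here.

\begin{question}
Under the hypothesis of Theorem \ref{thm:main}, does Tower Sealing hold at some Woodin cardinal in some generic extension?
\end{question}

\end{document}
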